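# Classical capacity of random quantum channels

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine, to leading order, the classical capacity and the regularized minimum output entropy of Haar random quantum channels in a range of dimensions where additivity fails. Let $k$ be the output dimension and $t$ the relative dimension of the random subspace, with $1\le tk^2\le k^{1/1000}$. When $k$ is large and the input dimension is large in terms of $k$, with high probability the capacity is $(2+o(1))t$ and the regularized minimum output entropy is $\log k-(2+o(1))t$. These are also the one-copy values. The channel is fixed before the number of uses tends to infinity. It follows that, for $tk^2\ge200$, the additivity violation of a random channel and its conjugate survives regularization. No subadditive bound that is invariant under complex conjugation can prove this. Our proof passes from arbitrarily many copies to two copies through a second-order form of Gaussian hypercontractivity.

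## 1 Preliminary

### 1.1 Introduction

For a channel $\Phi$ with output dimension $k$, let $S_{\min}(\Phi)$ be the minimum output entropy and $\chi(\Phi)$ the Holevo capacity. Their regularizations are
$$\bar S_{\min}(\Phi)=\lim_{N\to\infty}\frac1N S_{\min}(\Phi^{\otimes N}),\qquad \mathcal C(\Phi)=\lim_{N\to\infty}\frac1N\chi(\Phi^{\otimes N}).$$
The second is the classical capacity [Hol98, SW97]. By the definitions,
$$\chi(\Phi)\le \mathcal C(\Phi)\le\log k-\bar S_{\min}(\Phi),\qquad \chi(\Phi)\le\log k-S_{\min}(\Phi)\le\log k-\bar S_{\min}(\Phi).\tag{1.1}$$

Hastings [Has09] showed that $S_{\min}$ is not additive for a random channel $\Phi$ and its complex conjugate $\bar\Phi$. Proofs for Haar random subspaces were given in [ASW11, Fuk14], and the limiting one-copy entropy was computed in [BCN16]. These results leave the capacity of the random channel undetermined. Fukuda [Fuk14] asked whether $\bar S_{\min}$ and $\mathcal C$ are additive. He also asked whether the conjugate is the best partner for a violation, and whether violation is only a bipartite phenomenon.

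For special constructions much more is now known. Collins and Youn [CY22] violated additivity of $\bar S_{\min}$ in an infinite-dimensional commuting-operator model. Wang [Wan26] obtained unbounded two-copy gaps in finite dimensions. Non-additivity of the regularized relative entropy of entanglement and of the entanglement cost was proved by Sen, Lami and Rubboli and by Wang, respectively; see [GYZ26, Section 1.5]. We therefore claim no priority for the existence of non-additive regularized quantities.

Our subject is the typical channel, for which, to our knowledge, only bounds were available. Montanaro [Mon13] and Fukuda and Nechita [FN15] bounded $\bar S_{\min}$ through partial transposes. In [FN14], a fixed number of conjugate pairs was treated for a restricted class of inputs. Recently Guo, Yao and Zhou [GYZ26], and independently Nilsson, proved that the separable support function is multiplicative on conjugate pairs, which bounds the output purity of all tensor powers. These bounds do not distinguish $\Phi$ from $\bar\Phi$, so they cannot be sharp once $\Phi\otimes\bar\Phi$ violates additivity.

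In this paper we show that all four quantities in (1.1) agree to leading order for a Haar random channel, in a range that includes the onset of violation. Thus entanglement among any number of copies of $\Phi$ gives no leading-order gain, while a Bell state shared with $\bar\Phi$ does. In particular, non-additivity of $\bar S_{\min}$ is typical.

The main theorem is in Section 2. Section 3 proves a deterministic statement about all tensor powers from conditions on two copies, and Section 4 verifies these conditions for random channels. Section 5 compares the method with earlier bounds. Quoted results are collected in the Appendix.

### 1.2 Channel

Logarithms are natural, $\operatorname{tr}$ is the normalized trace, and $\|\cdot\|$ is the operator norm. We write $|\cdot|$ for the Euclidean norm of an array; for a matrix this is the Hilbert–Schmidt norm. The letters $C,c$ denote positive absolute constants which may change from line to line.

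Let $n=rl$ with positive integers $r,l$. An isometry $V:\mathbb C^l\to\mathbb C^k\otimes\mathbb C^n$ defines the channel $\Phi(\rho)=\operatorname{Tr}_{\mathbb C^n}V\rho V^*$, and $\bar V$ defines $\bar\Phi$. The channel is called random when $V$ is Haar distributed. Put
$$t=\frac l{kn}=\frac1{kr},\qquad \tau=tk^2,\qquad K=k^2-1 .$$

Choose Hermitian traceless $k\times k$ matrices $e_1,\dots,e_K$ with $\operatorname{tr}e_ge_h=\delta_{gh}$ and $\|e_g\|\le\sqrt2$. Normalized real and imaginary parts of the Weyl operators provide such a basis. Define
$$G_g=t^{-1/2}\,\Phi^*(e_g),\qquad e(y)=\sum_gy_ge_g,\qquad G(y)=\sum_gy_gG_g .$$
Note that $\|e(y)\|\le\sqrt k\,|y|$.

The Weyl extension $\tilde\Phi$ has an additional classical input, which selects a Weyl operator to be applied to the output of $\Phi$. By the argument of Shor [Sho04], in the form of [Fuk14, Lemma 6.2], any two channels with output dimension $k$ satisfy
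$$\mathcal C(\tilde\Phi)=\log k-\bar S_{\min}(\Phi),\qquad \mathcal C(\tilde\Phi\otimes\tilde\Psi)=2\log k-\bar S_{\min}(\Phi\otimes\Psi).\tag{1.2}$$

## 2 Capacity and additivity violation

We first recall the Bell state estimate of Hayden and Winter [HW08].

**Lemma 2.1.** *If $\tau\ge1$, then $2\log k-S_{\min}(\Phi\otimes\bar\Phi)\ge t(\log\tau-1)$.*

*Proof.* The image of the Bell state has overlap $p\ge t$ with the Bell state of the two outputs; see [Fuk14, proof of Lemma 2.1]. Measure this overlap and apply monotonicity to the relative entropy with respect to $I/k^2$. The entropy deficit is then at least
$$p\log(pk^2)+(1-p)\log(1-p)\ge p\log(pk^2)-p .$$
The last expression increases in $p$ when $pk^2\ge1$. ∎

**Theorem 2.2 (Main theorem).** *Let $\kappa=1/1000$. There is $k_0$ such that the following holds for all fixed $k\ge k_0$ and $r$ with $1\le\tau\le k^\kappa$. With probability tending to one as $l\to\infty$, each of the numbers*
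$$\chi(\Phi),\qquad \mathcal C(\Phi),\qquad \log k-S_{\min}(\Phi),\qquad \log k-\bar S_{\min}(\Phi)$$
*lies between $(2-k^{-\kappa})t$ and $(2+k^{-\kappa})t$.*

*Proof.* Put $L=\lfloor K^{1/500}\rfloor$ and $b=2+k^{-1/4}$. By Theorems 4.3 and 3.6, the following two statements hold with probability tending to one.

(a) For every real unit vector $y$, the largest eigenvalue of $G(y)$ is within $k^{-1/4}$ of $2$.

(b) For every $N$ and every $0\le\Pi\le I$ with $\|(\Phi^*)^{\otimes N}(\Pi)\|\ge\frac12$, there are positive matrices $\sigma_i=I+\sqrt t\,e(x^i)$, with $x^i$ real and $|x^i|\le b$, such that
$$\operatorname{tr}[\Pi\,(\sigma_1\otimes\dots\otimes\sigma_N)]\ge c\,e^{-CtN/L}.$$

By (1.1), it is enough to bound $\chi(\Phi)$ from below and $\log k-\bar S_{\min}(\Phi)$ from above.

Choose a real unit vector $y$ with $\|e(y)\|\le1+1/k$. For example, let $e(y)$ be diagonal with entries of equal modulus, apart from at most one zero. Let $\rho_\pm$ be the outputs of top eigenvectors of $\pm G(y)$. Testing against $e(y)$ and using (a) gives $\|\rho_+-\rho_-\|_1\ge4\sqrt t\,(1-Ck^{-1/4})$. Pinsker's inequality yields
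$$\chi(\Phi)\ge\tfrac18\|\rho_+-\rho_-\|_1^2\ge(2-Ck^{-1/4})t .$$

Next, suppose that an output of $\Phi^{\otimes j}$ has entropy $j(\log k-\Delta)$. Let $\Pi$ be a typical projection of a large tensor power of this output, acting on $N$ copies of $\mathbb C^k$. Then (b) applies, and $\operatorname{tr}\Pi\le e^{-N(\Delta-o(1))}$ as $N\to\infty$. For $0<\theta\le1$, Hölder's inequality gives
$$\big(c\,e^{-CtN/L}\big)^{1+\theta}\le(\operatorname{tr}\Pi)^\theta\prod_i\operatorname{tr}\sigma_i^{1+\theta}.$$
We have $\operatorname{tr}\sigma_i=1$, $\operatorname{tr}(\sigma_i-I)^2\le b^2t$ and $\|\sigma_i-I\|\le3\sqrt{tk}$. So Taylor's formula gives
$$\operatorname{tr}\sigma_i^{1+\theta}\le1+\tfrac12\theta(1+\theta)\,b^2t\,(1+C\sqrt{tk}).$$
Letting $N\to\infty$ with $\theta=L^{-1/2}$, we get $\Delta\le(2+CL^{-1/2})t$. This holds for every $j$, and $CL^{-1/2}\le k^{-\kappa}$ for large $k$. ∎

**Corollary 2.3.** *Suppose also that $\tau\ge200$, and put $\Psi=\bar\Phi$. If $k_0$ is large enough, then with probability tending to one,*
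$$\bar S_{\min}(\Phi)+\bar S_{\min}(\Psi)-\bar S_{\min}(\Phi\otimes\Psi)\ge(\log\tau-5-2k^{-\kappa})\,t>0$$
*and*
$$\mathcal C(\tilde\Phi\otimes\tilde\Psi)\ge\frac{\log\tau-1}{4+2k^{-\kappa}}\,\big(\mathcal C(\tilde\Phi)+\mathcal C(\tilde\Psi)\big).$$
*For $\tau$ comparable to $k^\kappa$, the factor in the second inequality is at least $c\log k$.*

*Proof.* We have $\bar S_{\min}(\Psi)=\bar S_{\min}(\Phi)$ and $\bar S_{\min}\le S_{\min}$. Combine Lemma 2.1, Theorem 2.2 and (1.2). ∎

**Remark 2.4.** The order of limits matters. A single event controls $\Phi^{\otimes N}$ for all $N$, including $N$ much larger than every dimension of the channel.

## 3 Technical part

In this section $\Phi$ is deterministic. For a finite family of matrices $X=(X_a)$, put
$$\alpha(X)=\sup_{|u|=1}\Big\|\sum_au_aX_a\Big\|^2,\qquad \beta(X)=\Big\|\sum_aX_a\otimes X_a^*\Big\|.$$
Equivalently, $\alpha(X)$ is the supremum of $\sum_a|\phi^*X_a\phi'|^2$ over unit vectors $\phi,\phi'$. Both quantities are subadditive under unions of families.

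Let $G^\pm$ be the family $(G_gG_h\pm G_hG_g)_{g,h}$, and let $G^{[j]}$ be the family of all $K^j$ products $G_{g_1}\cdots G_{g_j}$. We call $\Phi$ *$B$-regular* if the following conditions hold.

- **(R1)** For every real unit vector $y$, the largest eigenvalue of $G(y)$ is within $k^{-1/4}$ of $2$.
- **(R2)** $\|\sum_{g,h}o_{gh}G_g\otimes G_h\|\le B|o|$ for every matrix $o$.
- **(R3)** $\alpha(G^-)\le B^2$, $\alpha(G^+)\le16K$ and $\beta(G^\pm)\le BK$.
- **(R4)** $\alpha(G^{[j]})\le B^jK^{j/2}$ and $\beta(G^{[j]})\le B^jK^{3j/4}$ for $3\le j\le K$.

Throughout the section, $k$ is large, $\Phi$ is $B$-regular, and
$$L=\lfloor K^{1/500}\rfloor,\qquad 1\le\tau\le B\le L^{1/3},\qquad \lambda=K^{-3/4},\qquad m=L^{15},\qquad u=tL^6 .$$
In particular, $t\ge1/(2K)$ and $B^2tK\le L$. By (R1), $\|G(y)\|\le b|y|$ for real $y$, where $b=2+k^{-1/4}\le3$. Hence $\alpha(G)\le C$. By (R2), $\beta(G)\le B\sqrt K$.

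We call the $N$ copies of the input *sites*, and write $G^i$ for $G$ acting on site $i$. For $y=(y^1,\dots,y^N)\in(\mathbb C^K)^N$, put $G(y)=\sum_iG^i(y^i)$.

A polynomial on $(\mathbb C^K)^N$ is *multi-affine* if it has degree at most one in each block. Such a polynomial has the form $F(z)=\sum_{\mathbf g}F_{\mathbf g}\prod_iz^i_{g_i}$, where $\mathbf g\in\{0,\dots,K\}^N$ and $z^i_0=1$. We obtain $F(G)$ by substituting $G^i_g$ for $z^i_g$.

Let $\xi$ be a standard complex Gaussian vector, with $\mathbb E|\xi_a|^2=1$. For any polynomial $F$, put
$$\|F\|_{p,v}=\big(\mathbb E|F(\sqrt v\,\xi)|^p\big)^{1/p}.$$
If $F$ is multi-affine, then $\|F\|_{2,v}^2=\sum_{\mathbf g}v^{|\mathbf g|}|F_{\mathbf g}|^2$, where $|\mathbf g|$ counts the nonzero entries.

Given $0\le\Pi\le I$ on the $N$ outputs, define
$$F_\Pi(z)=\operatorname{tr}\Big[\Pi\bigotimes_i\big(I+\sqrt t\,e(z^i)\big)\Big].$$
Expanding $\Pi$ in products of the $e_g$ shows that
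$$F_\Pi(G)=(\Phi^*)^{\otimes N}(\Pi),\qquad \|F_\Pi\|_{2,1/t}^2=\operatorname{tr}\Pi^2\le1.\tag{3.1}$$

The first lemma is our only use of the theorem of [GYZ26].

**Lemma 3.1.** *Let $X^1,\dots,X^N$ be families with $\alpha(X^i)\le\alpha$ and $\beta(X^i)\le\beta$, and put $X^i_0=I$. For unit vectors $\phi,\phi'$,*
$$\sum_{a_1,\dots,a_N\ge0}\big|\phi^*(X^1_{a_1}\otimes\dots\otimes X^N_{a_N})\phi'\big|^2\le(1+2\alpha+\beta^2)^{N/2}.\tag{3.2}$$
*If each family has $K$ members, $\alpha\le C$ and $\beta\le CB\sqrt K$, then for multi-affine $F$ and $w>0$,*
$$\|F(X)\|\le\exp\{CN(w+B^2w^2K)\}\,\|F\|_{2,1/w}.\tag{3.3}$$

*Proof.* Regard matrices as bipartite vectors, and apply Theorem A.1 to $M_i=\sum_{a\ge0}\operatorname{vec}(X^i_a)\operatorname{vec}(X^i_a)^*$. Dropping the index $i$, we have
$$h_{\rm sep}(M\otimes\bar M)=\max_{\phi,\phi'}\sum_{a,a'\ge0}|\phi^*(X_a\otimes\bar X_{a'})\phi'|^2 .$$
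The term $a=a'=0$ is at most $1$. The terms with exactly one zero index sum to at most $2\alpha$. The remaining sum is a matrix element, between unit vectors, of $T\otimes\bar T$, where $T=\sum_{a\ge1}X_a\otimes X_a^*$. So it is at most $\beta^2$. This proves (3.2). For (3.3), apply (3.2) to $\sqrt w\,X^i$ and use Cauchy–Schwarz. ∎

Next we replace an optimal input by one in which all linear observables are concentrated. The tilting is similar in spirit to the reweighting in [BKS17].

**Lemma 3.2.** *Let $0\le\Pi\le I$ and $H=F_\Pi(G)$, and suppose that $\|H\|\ge\frac12$. There are a unit vector $\phi$ and a real $x$, with $|x^i|\le b$ for all $i$, such that*
$$\phi^*H\phi\ge c\,e^{-tN/L}\tag{3.4}$$
*and, for all real $y$,*
$$\phi^*e^{G(y)-x\cdot y}\phi\le\exp\{C\lambda^2N+C|y|^2/\lambda\}.\tag{3.5}$$

*Proof.* Let $\psi$ be a unit top eigenvector of $H$. Choose a real $x$ that maximizes
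$$\log\psi^*e^{\lambda G(x)}\psi-\lambda|x|^2/2$$
subject to $|x^i|\le4$ for all $i$. Put
$$A_i=\lambda G^i(x^i)/2,\qquad A=\sum_iA_i,\qquad \phi_\theta=e^{(1-\mathrm i\theta)A}\psi/|e^A\psi|\quad(\theta\in\mathbb R).$$
Shrinking $x^i$ cannot increase the objective. Differentiating gives $|x^i|^2\le\phi_0^*G^i(x^i)\phi_0\le b|x^i|$, so $|x^i|\le b$.

We show that (3.5) holds for every $\phi_\theta$ with $|\theta|\le1$. Suppose first that all $|y^i|\le\lambda$. The positive matrices
$$e^{(1+\mathrm i\theta)A_i}e^{G^i(y^i)}e^{(1-\mathrm i\theta)A_i}\quad\text{and}\quad e^{2A_i+G^i(y^i)}$$
both equal $I+2A_i+G^i(y^i)$ up to an error of norm $C\lambda^2$. So the first is at most $e^{C\lambda^2}$ times the second. Taking tensor products and using the maximality of $x$,
$$\phi_\theta^*e^{G(y)}\phi_\theta\le e^{C\lambda^2N}\,\frac{\psi^*e^{\lambda G(x+y/\lambda)}\psi}{\psi^*e^{\lambda G(x)}\psi}\le\exp\Big\{C\lambda^2N+x\cdot y+\frac{|y|^2}{2\lambda}\Big\}.$$
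A site with $|y^i|>\lambda$ can be removed first, because its factor in (3.5) is at most $e^{6|y^i|}\le e^{6|y^i|^2/\lambda}$.

To choose $\theta$, consider the entire function $f(z)=\phi_0^*e^{zA}He^{-zA}\phi_0$. It satisfies
$$f(1)=\|H\|,\qquad f(\mathrm i\theta)=\phi_\theta^*H\phi_\theta\in[0,1].$$
If $0\le\operatorname{Re}z\le1/\lambda$, then $\|e^{\pm zA_i}\|\le C$. So (3.3) applies to the families $e^{zA_i}G^ie^{-zA_i}$. With $w=t$ and (3.1), it gives $|f(z)|\le e^{CLtN}$. By the three lines theorem, $|f(z)e^{-\gamma z}|\le1$ on this strip, where $\gamma=C\lambda LtN$.

Let $\omega>0$ be the harmonic measure of $[-\mathrm i,\mathrm i]$, seen from $1$, in the strip $0<\operatorname{Re}z<2$. The two constants theorem gives
$$\tfrac12e^{-\gamma}\le\max_{|\theta|\le1}f(\mathrm i\theta)^\omega .$$
Since $\gamma/\omega\le tN/L$ for large $k$, some $\phi_\theta$ with $|\theta|\le1$ satisfies (3.4). ∎

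The following lemma is the step that fails when a channel is paired with its conjugate. For a symmetric $NK\times NK$ matrix $Q$ with $K\times K$ blocks $Q^{ij}$, write $Q(G)=\sum_{i,j,g,h}Q^{ij}_{gh}G^i_gG^j_h$.

**Lemma 3.3.** *If $Q$ is complex symmetric and its diagonal blocks vanish, then*
$$\|Q(G)\|\le C\big(N\|Q\|+BK^{3/8}\sqrt N\,|Q|\big).$$

*Proof.* By separating real and imaginary parts, we may assume that $Q$ is real. Put $Y^i_g=\sum_{j,h}Q^{ij}_{gh}G^j_h$ and $h_i^2=\sum_j|Q^{ij}|^2$. We first prove that every unit vector $\psi$ satisfies
$$\Big|\sum_g\psi^*G^i_gY^i_g\psi\Big|\le b\Big(\sum_g|Y^i_g\psi|^2\Big)^{1/2}+CBK^{3/8}h_i .\tag{3.6}$$

Fix $i$ with $h_i>0$ and write $o_j=Q^{ij}$. Call $j$ heavy if $|o_j|>K^{-3/8}h_i$. The sum of $|o_j|$ over heavy $j$ is at most $K^{3/8}h_i$. By (R2), deleting the heavy sites changes the left side of (3.6) by at most $BK^{3/8}h_i$. By (R1), it changes the square root by at most $bK^{3/8}h_i$. So it is enough to prove (3.6) with $Y^i_g$ replaced by the sum $Y_g$ over the remaining sites.

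We measure the $Y_g$ jointly, in the manner of Arthurs and Kelly [AK65]. Let $\varphi^2$ be the density of a centered Gaussian vector $p\in\mathbb R^K$ with covariance $\sigma^2I$, where $\sigma^2=K^{1/4}/h_i^2$. Put
$$Y(p)=\sum_gp_gY_g,\qquad \Xi(p)=\varphi(p)e^{\mathrm iY(p)}\psi,\qquad D_g=-\mathrm i\,\partial/\partial p_g .$$
The Fourier transform turns $D_g$ into multiplication by a real coordinate. Hence (R1) gives
$$\Big|\sum_g\langle\Xi,G^i_gD_g\Xi\rangle\Big|\le b\Big(\sum_g\|D_g\Xi\|_{L^2}^2\Big)^{1/2}.\tag{3.7}$$
Differentiation shows that
$$D_g\Xi=\varphi\,e^{\mathrm iY(p)}\Big(\frac{\mathrm ip_g}{2\sigma^2}+Y_g+E_g(p)\Big)\psi,\qquad E_g(p)=\int_0^1\big(e^{-\mathrm isY(p)}Y_ge^{\mathrm isY(p)}-Y_g\big)ds .$$

Let $o_{j,g}$ be row $g$ of $o_j$. The operator $E_g(p)$ is a sum of one-site terms. The term at site $j$ has norm at most $C|o_j^Tp||o_{j,g}|$. It is linear in $p$ up to an error of norm $C|o_j^Tp|^2|o_{j,g}|$. Therefore
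$$\sum_g\mathbb E\|E_g(p)\|^2\le C\sigma^2h_i^4=CK^{1/4}h_i^2,\qquad \sum_g\|\mathbb EE_g(p)\|\le C\sigma^2\sqrt K\sum_j|o_j|^3\le CK^{3/8}h_i .$$
Also $\sum_g\mathbb Ep_g^2/(4\sigma^4)=K^{3/4}h_i^2/4$. Since $G^i_g$ commutes with $Y(p)$, the sum on the left of (3.7) equals $\sum_g\psi^*G^i_g(Y_g+\mathbb EE_g)\psi$. Substituting these estimates in (3.7) proves (3.6).

Now fix $h$. Let $M$ be the maximum of $\|Q(G)\|$ over real symmetric $Q$ with vanishing diagonal blocks, $\|Q\|\le1$ and $|Q|\le h$. We have $\sum_{i,g}(Y^i_g)^2=(Q^2)(G)$. The diagonal blocks of $Q^2$ contribute at most $b^2h^2$ in norm. Deleting them from the positive contraction $Q^2$ leaves a matrix of the same class. Summing (3.6) over $i$ therefore gives
$$M\le b\sqrt N\,(M+b^2h^2)^{1/2}+CBK^{3/8}\sqrt N\,h .$$
Thus $M\le C(N+BK^{3/8}\sqrt N\,h)$, and the lemma follows by scaling. ∎

We now bound an operator norm by a high Gaussian moment.

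**Lemma 3.4.** *If $F$ is multi-affine with real coefficients, then $\|F(G)\|\le e^{CtN/L}\,\|F\|_{2m,\,2/u}$.*

*Proof.* Consider first a single site. Let $\xi_0,\dots,\xi_m$ be independent standard complex Gaussian vectors in $\mathbb C^K$. Put $A_s=\sqrt u\,G(\bar\xi_s)$ for $s\ge0$, and $\zeta_s=(\xi_0+\xi_s)/\sqrt u$ for $s\ge1$. Define
$$X=I+A_0+\tfrac12A_0^2+\tfrac12\sum_{1\le s<s'\le m}[A_s,A_{s'}]+\sum_{j=3}^m\ \sum_{1\le s_1<\dots<s_j\le m}A_{s_1}\cdots A_{s_j}.$$
For $j\ge0$ and $1\le s_1<\dots<s_j\le m$, Wick's formula gives
$$\mathbb E\big[X\,\zeta_{s_1,g_1}\cdots\zeta_{s_j,g_j}\big]=G_{g_1}\cdots G_{g_j}.$$
Indeed, only the part of $X$ of degree $j$ contributes. For $j=2$, the term $A_0^2/2$ gives half the anticommutator and the next term gives half the commutator.

Take independent copies of this construction at the $N$ sites. Since $F$ is multi-affine,
$$F(G)^m=\mathbb E\Big[(X^1\otimes\dots\otimes X^N)\prod_{s=1}^mF(\zeta_s)\Big].$$
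Let $\psi$ be a unit eigenvector of the Hermitian matrix $F(G)$ for an eigenvalue of largest modulus. The Cauchy–Schwarz and Hölder inequalities give
$$\|F(G)\|^m\le\Big(\mathbb E\big|\psi^*(X^1\otimes\dots\otimes X^N)\psi\big|^2\Big)^{1/2}\|F\|_{2m,2/u}^m .\tag{3.8}$$

Expand $X-I$ in orthonormal monomials of the $\bar\xi_s$. The expectation in (3.8) is then the left side of (3.2) for the family of coefficients. For $\nu=\alpha$ or $\nu=\beta$, the value of $\nu$ on this family is at most
$$u\,\nu(G)+u^2\nu(G^+)+(mu)^2\nu(G^-)+\sum_{j=3}^m(mu)^j\nu(G^{[j]}).$$
We have $Bmu\le L^{22}/K\le K^{-0.95}$ and $u\ge1/(2K)$. By (R3) and (R4), the last two terms sum to at most $CK^{-1.35}$ for $\alpha$, and to at most $CK^{-0.6}$ for $\beta$. So we may take $\alpha=C(u+u^2K)$ and $\beta=CBu\sqrt K$ in (3.2). Taking the $m$-th root in (3.8) leaves the factor
$$\exp\{CN(u+B^2u^2K)/m\}\le\exp\{CtN/L^2\}.\qquad∎$$

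Ordinary hypercontractivity gives $\|F\|_{p,v}\le\|F\|_{2,pv/2}$ [Jan83], which is too weak here. The next theorem replaces $p$ by $p^{1/3}$, at the price of a shift and a quadratic tilt. For a complex symmetric matrix $Q$, put $T_Q=\exp(\frac12\sum_{a,a'}Q_{aa'}\partial_a\partial_{a'})$.

**Theorem 3.5.** *For every polynomial $F$ on $\mathbb C^d$, $p\ge2$ and $v>0$,*
$$\|F\|_{p,v}\le\sup_{y\in\mathbb C^d,\ \|Q\|\le4v}\exp\Big\{-\frac1{300p}\Big(\frac{|y|^2}v+\frac{|Q|^2}{v^2}\Big)\Big\}\,\big\|(T_QF)(y+\cdot)\big\|_{2,\,32p^{1/3}v}.$$

*Proof.* We may assume that $v=1$ and $F\ne0$. Identify $w\in\mathbb R^{2d}$ with $Jw/\sqrt2\in\mathbb C^d$, where $J=(I,\mathrm iI)$. Let $\gamma$ be the standard Gaussian measure on $\mathbb R^{2d}$, and let $D(\cdot)$ denote relative entropy with respect to $\gamma$. Below, $Z,Z'$ are independent vectors of law $\gamma$. Put $f=\log|F|$.

*Step 1: an extremal law with a Poincaré inequality.* Fix a closed ball $\mathcal B$. For a random vector $X\in\mathcal B$ independent of $Z,Z'$, put $Y=(X+\sqrt3Z)/2$. Choose the law of $X$ to maximize
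$$p\,\mathbb Ef(X)-D(X)+2D(Y).$$
The maximum exists by weak compactness: the first two terms are upper semicontinuous, and the last is continuous. Compare with the law proportional to $1_{\mathcal B}|F|^p\gamma$, and use $0\le D(Y)\le D(X)/4$ from (A.1). This gives
$$\frac1p\log\int_{\mathcal B}|F|^pd\gamma\le\mathbb Ef(X)-\frac{D(X)}{2p}.\tag{3.9}$$

Multiply the optimal law by $1+\varepsilon g$, where $g$ is bounded and has mean zero. The second derivative at $\varepsilon=0$ is nonpositive, so
$$\mathbb E\big(\mathbb E[g(X)|Y]\big)^2\le\tfrac12\mathbb Eg(X)^2 .$$
Taking adjoints, $\operatorname{Var}\mathbb E[q(Y)|X]\le\frac12\operatorname{Var}q(Y)$ for every square-integrable $q$. Given $X$, the Gaussian Poincaré inequality applies to $Y$ with constant $3/4$. The law of total variance now gives
$$\operatorname{Var}q(Y)\le2\,\mathbb E|\nabla q(Y)|^2 .\tag{3.10}$$
In particular, the covariance $\Sigma$ of $Y$ satisfies $\Sigma\le2I$.

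Let $p_Y$ be the density of $Y$, and put $s(Y)=\nabla\log p_Y(Y)+Y$ and $R=\mathbb E|s|^2$. By (A.1), $R\le2D(X)$. With $\mu=\mathbb EY$, integration by parts gives $\mathbb Es=\mu$ and $\mathbb E\,s(Y-\mu)^T=\Sigma-I$. Consequently
$$|\mu|^2\le R,\qquad|\Sigma-I|^2\le2R.\tag{3.11}$$

*Step 2: Gaussian approximation.* Put $W=Y+\sigma Z'$, where $\sigma^6=64p$. Let $W'$ be Gaussian with the same mean and covariance as $W$, and put $q=\nabla\log(p_W/p_{W'})$. By integration by parts, each component $q_a(W)$ is orthogonal to all affine functions of $W$. We also have
$$\mathbb E[\nabla\log p_Y(Y)|W]=\nabla\log p_W(W),\qquad\mathbb E[Y|W]=W+\sigma^2\nabla\log p_W(W).$$
Thus $\mathbb E[s|W]$ differs from $(1+\sigma^2)q(W)$ by an affine function. Writing $\tilde q(Y)=\mathbb E[q(W)|Y]$, we obtain
$$(1+\sigma^2)\,\mathbb E|q|^2=\mathbb E\,s\cdot\tilde q\le\sqrt R\,(\mathbb E|\tilde q|^2)^{1/2}.\tag{3.12}$$

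Each $\tilde q_a$ has mean zero, and
$$\mathbb E\nabla\tilde q_a=\sigma^{-2}\mathbb E[q_a(W)(W-Y)]=-\sigma^{-2}\mathbb E[\tilde q_a(Y)(Y-\mu)].$$
Hence $|\mathbb E\nabla\tilde q_a|^2\le2\sigma^{-4}\mathbb E\tilde q_a^2$. Next,
$$\nabla^2\tilde q_a=\sigma^{-2}\mathbb E[q_a(W)(Z'Z'^T-I)|Y],$$
so Bessel's inequality gives $\mathbb E|\nabla^2\tilde q_a|^2\le2\sigma^{-4}\mathbb Eq_a^2$. Applying (3.10) twice,
$$\mathbb E\tilde q_a^2\le4\sigma^{-4}\,\mathbb E\tilde q_a^2+8\sigma^{-4}\,\mathbb Eq_a^2 .$$
Since $\sigma^4\ge16$, we get $\mathbb E|\tilde q|^2\le16\sigma^{-4}\mathbb E|q|^2$. Then (3.12) gives $\mathbb E|q|^2\le16R\sigma^{-8}$. The covariance of $W'$ is at most $2\sigma^2I$, so its logarithmic Sobolev inequality yields
$$D(W\|W')\le16R\sigma^{-6}\le\frac{D(X)}{2p}.$$

*Step 3: return to $F$.* The vector $2W$ is $X$ plus an independent isotropic Gaussian vector, and $f$ is plurisubharmonic. Together with the Gibbs variational inequality, this gives
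$$\mathbb Ef(X)\le\mathbb Ef(2W)\le\tfrac12\log\mathbb E|F(2W')|^2+\frac{D(X)}{4p}.\tag{3.13}$$

As a complex vector, $2W'$ has mean $y=\sqrt2J\mu$ and covariance $\Gamma=2J(\Sigma+\sigma^2I)J^*\le32p^{1/3}I$. Because $JJ^T=0$, its pseudo-covariance is $Q=2J(\Sigma-I)J^T$. So $\|Q\|\le4$, and (3.11) gives $|y|^2+|Q|^2\le68D(X)$. By Wick's formula,
$$\mathbb E|F(2W')|^2=\mathbb E|(T_QF)(y+\Gamma^{1/2}\xi)|^2\le\|(T_QF)(y+\cdot)\|^2_{2,32p^{1/3}}.$$
Insert this and (3.13) in (3.9), and let $\mathcal B$ increase to the whole space. ∎

We can now prove the statement about all tensor powers.

**Theorem 3.6.** *Let $N\ge1$ and $0\le\Pi\le I$, and suppose that $\|(\Phi^*)^{\otimes N}(\Pi)\|\ge\frac12$. There are real $x^i$ with $|x^i|\le b$ such that the matrices $\sigma_i=I+\sqrt t\,e(x^i)$ are positive and*
$$\operatorname{tr}[\Pi\,(\sigma_1\otimes\dots\otimes\sigma_N)]\ge c\,e^{-CtN/L}.$$

*Proof.* Take $\phi$ and $x$ from Lemma 3.2. Put $\hat G^i_g=G^i_g-x^i_g$, and define the multi-affine polynomial with real coefficients
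$$a(\zeta)=\phi^*\prod_i\big(I+\hat G^i(\zeta^i)\big)\phi .$$

*Step 1: reduction to a bound on $a$.* Expanding $F_\Pi$ around $x$ and using Cauchy–Schwarz,
$$\phi^*F_\Pi(G)\phi\le\|F_\Pi(x+\cdot)\|_{2,1/(2t)}\ \|a\|_{2,2t}.$$
We have $\sigma_i\ge I/2$, since $3\sqrt{tk}\le\frac12$. For any $k\times k$ matrix $Y$, it follows that
$$\operatorname{tr}(\sigma_iY^*Y)-|\operatorname{tr}\sigma_iY|^2=\min_{z\in\mathbb C}\operatorname{tr}\big(\sigma_i|Y-z|^2\big)\ge\tfrac12\sum_g|\operatorname{tr}e_gY|^2,$$
where $|Y-z|^2$ here means $(Y-z)^*(Y-z)$. Inequalities between positive Hermitian forms tensorize. With $\sigma=\bigotimes_i\sigma_i$, we get
$$\|F_\Pi(x+\cdot)\|^2_{2,1/(2t)}\le\operatorname{tr}\sigma\Pi^2\le\operatorname{tr}\sigma\Pi .$$
By (3.4), it remains to prove that
$$\|a\|_{2,2t}\le e^{CtN/L}.\tag{3.14}$$

*Step 2: Gaussian moments.* The polynomial $F(z)=a(2t(z-x))$ satisfies $\phi^*F(G)\phi=\|a\|_{2,2t}^2$. Put
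$$v_0=8t^2/u=8tL^{-6},\qquad v_1=32(2m)^{1/3}v_0\le Ct/L .$$
Lemma 3.4 bounds $\|a\|^2_{2,2t}$ by $e^{CtN/L}\|a(\cdot-2tx)\|_{2m,v_0}$. Theorem 3.5 then gives, with $y'=y-2tx$,
$$\|a\|_{2,2t}^2\le e^{CtN/L}\sup_{y,Q}\ \exp\Big\{-\frac{|y|^2}{600mv_0}-\frac{|Q|^2}{600mv_0^2}\Big\}\,\|(T_Qa)(y'+\cdot)\|_{2,v_1}.\tag{3.15}$$
Deleting the diagonal blocks of $Q$ does not change $T_Qa$ and does not increase $|Q|$. So we may assume that these blocks vanish and that $\|Q\|\le8v_0$.

*Step 3: a product of three operators.* By duality, the last norm in (3.15) is the supremum of $|(P(\partial)T_Qa)(y')|$ over multi-affine $P$ with $\|P\|_{2,1/v_1}\le1$.

Let $\omega_i=2e^{\mathrm i\vartheta_i}$, where the $\vartheta_i$ are independent with density $(1+\cos\vartheta)/2\pi$. Then $\mathbb E\omega_i=1$ and $\mathbb E\omega_i^j=0$ for all $j\ge2$. Let $\omega$ act by multiplying block $i$ by $\omega_i$. We claim that
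$$(P(\partial)T_Qa)(y')=\mathbb E\ \phi^*\,e^{\hat G(\omega y')}\;e^{Q(\omega\hat G)/2}\;P(\omega\hat G)\,\phi .\tag{3.16}$$
To see this, expand the right side in monomials. The expectation removes every monomial in which a site occurs twice. What remains is the multi-affine part of $e^{y'\cdot z+z^TQz/2}P(z)$, evaluated at $\hat G$ in the state $\phi$. This equals the left side, by the definition of $a$.

We bound the three factors uniformly in $\omega$.

For the first, put $E_i=\hat G^i(\omega_iy'^i)$, so that $\|E_i\|\le C|y'^i|$. Then
$$e^{E_i}e^{E_i^*}\le e^{C|y'^i|^2}e^{E_i+E_i^*}.$$
This follows from Taylor's formula if $|y'^i|\le1$, and from the norm bound otherwise. By (3.5),
$$\log\big|(e^{\hat G(\omega y')})^*\phi\big|\le C\big(\lambda^2N+t^2N/\lambda+|y|^2/\lambda\big)\le CtN/L+C|y|^2/\lambda .$$

For the second, put $Q'=\omega Q\omega$. Then $Q(\omega\hat G)=Q'(G)-2G(Q'x)+x^TQ'x$. The last two terms have norm at most $CN\|Q\|$. Lemma 3.3 therefore gives
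$$\|Q(\omega\hat G)\|\le C\big(Nv_0+BK^{3/8}\sqrt N\,|Q|\big).$$

For the third, (3.3) applies to the families $\omega_i\hat G^i$ with $w=v_1$. It gives $\|P(\omega\hat G)\|\le e^{CtN/L}$.

*Step 4: the supremum.* Since $mv_0\le8L^{10}/K$ and $\lambda=K^{-3/4}$, the penalty on $y$ in (3.15) absorbs $C|y|^2/\lambda$. The terms containing $Q$ satisfy
$$CBK^{3/8}\sqrt N\,|Q|-\frac{|Q|^2}{600mv_0^2}\le CB^2K^{3/4}mv_0^2N\le CL^4K^{-1/4}\,tN\le CtN/L .$$
This proves (3.14). ∎

## 4 Random channels are regular

Let $Y_1,\dots,Y_{kr}$ be independent $l\times l$ matrices with independent complex Gaussian entries of variance $1/l$. If $Y$ is their column, then $V=Y(Y^*Y)^{-1/2}$ is a Haar isometry. For a Hermitian $kr\times kr$ matrix $E$, put
$$\Gamma(E)=\sqrt t\sum_{a,a'}E_{aa'}(Y_a^*Y_{a'}-\delta_{aa'}I).$$
With $E_g=e_g\otimes I_r$, define
$$G_g[z]=\big(I+z\sqrt t\,\Gamma(I)\big)^{-1/2}\,\Gamma(E_g)\,\big(I+z\sqrt t\,\Gamma(I)\big)^{-1/2}.$$
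Then $G_g=G_g[1]$. The coefficient of $z^d$ is a polynomial of degree at most $2d+2$ in the $Y_a$ and their adjoints.

The strong limit of the $Y_a$ is the circular system $Y_a^\infty=R_a+R_a'^{\,*}$, where $R_a,R'_a$ are creation operators with orthogonal ranges on a full Fock space. Substitution gives
$$\Gamma^\infty(E)=\Lambda(E)+\Lambda(E)^*+\sqrt t\sum_{a,a'}E_{aa'}R'_aR_{a'}'^{\,*},\qquad\Lambda(E)=\sqrt t\sum_{a,a'}E_{aa'}R'_aR_{a'}.$$
The third term has norm $\sqrt t\|E\|$, and $\Lambda(E)^*\Lambda(E')=\operatorname{tr}(EE')$. Hence $\|\Gamma^\infty(I)\|\le3$, and the operators $\Lambda_g=\Lambda(E_g)$ are isometries with orthogonal ranges. For large $k$ and $|z|\le18$,
$$G^\infty_g[z]=\Lambda_g+\Lambda_g^*+P_g,\qquad\|P_g\|\le C\sqrt t .\tag{4.1}$$

We need the following Haagerup-type inequalities; compare [Buc99, FHS22].

**Lemma 4.1.** *Let $x_g$ be a family of the form (4.1), with $\tau\ge1$. For arbitrary bounded operators $T_{g_1\dots g_j}$, put $\|T\|_{(2)}=(\sum\|T_{g_1\dots g_j}\|^2)^{1/2}$. Then*
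$$\Big\|\sum x_{g_1}\cdots x_{g_j}\otimes T_{g_1\dots g_j}\Big\|\le(C\sqrt\tau)^jK^{\lfloor j/2\rfloor/2}\,\|T\|_{(2)},$$
$$\Big\|\sum(x_gx_h-\delta_{gh})\otimes T_{gh}\Big\|\le C\tau\,\|T\|_{(2)} .$$

*Proof.* The row norm of a family $(X_a)$ is $\|\sum X_aX_a^*\|^{1/2}$, and its column norm is $\|\sum X_a^*X_a\|^{1/2}$. Either one, multiplied by $\|T\|_{(2)}$, bounds $\|\sum X_a\otimes T_a\|$. Both are submultiplicative when we form the family of all products of two families.

The family $(\Lambda_g)$ has row norm $1$ and column norm $\sqrt K$. For $(\Lambda_g^*)$ these values are exchanged. Both norms of $(P_g)$ are at most $C\sqrt\tau$. Expand the word into $3^j$ types. Use the row norm if a type has no more factors $\Lambda^*$ than factors $\Lambda$, and use the column norm otherwise. This proves the first inequality.

For $j=2$, only two types incur a factor $\sqrt K$. One is $\Lambda_g^*\Lambda_h=\delta_{gh}$, which has been subtracted. The other consists of the matrix units $\Lambda_g\Lambda_h^*$. Its contribution is the norm of the operator matrix $(T_{gh})$, which is at most $\|T\|_{(2)}$. ∎

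Theorem A.2 concerns independent matrices on two tensor factors, whereas our conditions have the same matrices on both. The following decoupling lemma bridges the gap. It is here that the entries must be complex.

**Lemma 4.2.** *Let $\mathcal P(Y,Y')$ be a fixed polynomial of degree at most $d$ in $Y_a\otimes I$, $I\otimes Y'_a$ and their adjoints. For every $\varepsilon>0$, with probability tending to one,*
$$\|\mathcal P(Y,Y)\|\le3^d\,\|\mathcal P(Y^\infty,Y^\infty)\|_{\min}+\varepsilon .$$

*Proof.* For real $\rho$ with $\rho^2\le\frac12$, let $(Z,Z')$ be jointly circularly symmetric Gaussian tuples, independent of $Y$. Give their entries variance $(1-\rho^2)/l$. Give corresponding entries of $Z$ and $Z'$ covariance $-\rho^2/l$, and let all other covariances vanish. Then $\rho Y+Z$ and $\rho Y+Z'$ are independent copies of $Y$.

By Wick's formula,
$$h(\rho)=\mathbb E\big[\mathcal P(\rho Y+Z,\rho Y+Z')\,\big|\,Y\big]$$
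is a polynomial in $\rho$ of degree at most $d$. Fix $p\ge1$ and equip random matrices with the norm $(\mathbb E\|\cdot\|^p)^{1/p}$. By Jensen's inequality and Theorem A.2, the norm of $h(\rho)$ is at most $\|\mathcal P(Y^\infty,Y^\infty)\|_{\min}+o(1)$, uniformly for $\rho^2\le\frac12$. Chebyshev's extremal inequality, applied to linear functionals, bounds the norm of $h(1)$ by $(1+\sqrt2)^d$ times this number.

At $\rho=1$, contractions within one tensor factor vanish. Thus $h(1)-\mathcal P(Y,Y)$ is a fixed finite linear combination of terms with $j\ge1$ contractions between the two factors. As the entries are circularly symmetric, each contraction pairs a matrix with an adjoint. A term therefore has the form
$$l^{-j}\sum_{p_1,q_1,\dots,p_j,q_j}A_0E_{p_1q_1}A_1\cdots E_{p_jq_j}A_j\ \otimes\ A'_0E_{q_{\pi(1)}p_{\pi(1)}}A'_1\cdots E_{q_{\pi(j)}p_{\pi(j)}}A'_j .$$
Here the $E_{pq}$ are matrix units, $\pi$ is a permutation, and the $A_i,A'_i$ are words in the $Y_a,Y_a^*$.

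Each summation joins the right end of an unprimed word to the left end of a primed word, or conversely. This produces two open chains and some closed loops. Each loop contains one of $A_1,\dots,A_{j-1}$, so there are at most $j-1$ loops. A loop is a trace and costs a factor $l$. The open chains give a tensor product, possibly multiplied by the flip. Hence the term has norm at most $l^{-1}\prod_i\|A_i\|\|A'_i\|$, which tends to zero in $L^p$.

We have shown that, for every $p$,
$$\limsup_l\big(\mathbb E\|\mathcal P(Y,Y)\|^p\big)^{1/p}\le3^d\|\mathcal P(Y^\infty,Y^\infty)\|_{\min}.$$
Markov's inequality with $p\to\infty$ finishes the proof. ∎

**Theorem 4.3.** *Under the assumptions of Theorem 2.2, the random channel is $C\tau$-regular with probability tending to one, and $\tau\le C\tau\le L^{1/3}$.*

*Proof.* The last assertion holds for a constant $C\ge1$ and large $k$, because $L^{1/3}$ is of order $k^{1/750}$. As $k$ is fixed, there are finitely many conditions, each over a finite-dimensional space of coefficients. A finite net argument reduces them to fixed choices of coefficients.

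Condition (R1) and the bounds on $\alpha$ concern one tensor factor, so strong convergence applies directly. For a real unit vector $y$, the operator $G^\infty(y)$ is within $C\sqrt{tk}=o(k^{-1/4})$ of $\Lambda+\Lambda^*$, where $\Lambda=\sum_gy_g\Lambda_g$ is a proper isometry. The spectrum of $\Lambda+\Lambda^*$ is $[-2,2]$, which gives (R1). Lemma 4.1 with scalar coefficients gives the bounds on $\alpha$ in (R3) and (R4).

Each remaining condition bounds a polynomial $\mathcal P(G\otimes I,I\otimes G)$ that is homogeneous of some degree $j$. Let $M$ be the supremum over $|z|=18$ of its minimal tensor norm at $G^\infty[z]$. By Lemma 4.1 and $\|G_g^\infty[z]\|\le C$:

- For (R2), $M\le C\tau|o|$. Apply the first inequality twice, with words of length one.
- For $\beta(G^\pm)$, $M\le C\tau K$. Apply the second inequality, and bound the $K$ subtracted terms separately.
- For words of length $i\ge3$, $M\le(C\sqrt\tau)^iK^{3i/4}$. Apply the first inequality.

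Expand $\mathcal P(G[z]\otimes I,I\otimes G[z])=\sum_dz^d\mathcal P_d(Y,Y)$. The polynomial $\mathcal P_d$ has degree at most $2d+2j$. By Cauchy's estimate, its norm at $Y^\infty$ is at most $18^{-d}M$. Lemma 4.2 gives, for each fixed $d$ and $\varepsilon>0$, with probability tending to one,
$$\|\mathcal P_d(Y,Y)\|\le9^j2^{-d}M+\varepsilon .$$
On the event that $\|\Gamma(I)\|$ and all $\|\Gamma(E_g)\|$ are at most $4$, the series converges at $z=1$ uniformly in $l$. This event has probability tending to one. The norm at $z=1$ is therefore at most $2\cdot9^jM+o(1)$ in probability. The factor $2\cdot9^j$ is absorbed into the constant in $B=C\tau$. ∎

## 5 Earlier bounds and ours

Suppose that $U(\Phi)$ is an upper bound for $\log k-S_{\min}(\Phi)$, is subadditive under tensor products, and satisfies $U(\bar\Phi)=U(\Phi)$. Lemma 2.1 then forces
$$U(\Phi)\ge\tfrac12t(\log\tau-1).$$
The bounds from partial transposition [Mon13, FN15] and from conjugate pairing [GYZ26] are of this kind. For large $\tau$, none of them can reach the value $2t$.

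Our argument uses conjugate pairing only for error terms. The distinction between $\Phi$ and $\bar\Phi$ enters through (R2), applied to two different sites in Lemma 3.3. For a conjugate pair, the Bell state shows that $\sum_gG_g\otimes\bar G_g$ has norm of order $K$. For two copies of $\Phi$, condition (R2) bounds $\sum_gG_g\otimes G_g$ by $B\sqrt K$.

A two-site condition would be of no use if correlations could be hidden among very many sites. Lemma 3.4 and Theorem 3.5 rule this out at the required precision, by reducing an arbitrary polynomial to linear and quadratic forms.

Theorem 3.5 is related to Latała's moment estimates [Lat06] and to Eldan's decomposition of measures into tilts [Eld18]. Here the constants must be independent of both the degree and the dimension. Step 1 of its proof exploits the relation between entropy contraction and maximal correlation [AG76]. The repeated Poincaré inequality in Step 2 resembles the use of higher-order Stein kernels in [Fat21].

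## 6 Concluding remark

For Haar random channels with $1\le tk^2\le k^{1/1000}$, the one-copy formula gives the classical capacity to leading order. For $tk^2\ge200$, the conjugate pair still violates additivity after regularization.

The theorem has three limitations. It gives additivity of tensor powers only up to a relative error $2k^{-\kappa}$ or so in the entropy deficit, not exactly. It does not quantify how large $l$ must be. It also does not reach the scaling $l=an$, with $a$ fixed and $k\to\infty$, of [Fuk14], where $\tau=ak$. We have not optimized the exponent $\kappa$, but that scaling appears to need tilts of unbounded degree in Theorem 3.5.

It also remains open whether Bell pairs give the leading order of $2\log k-\bar S_{\min}(\Phi\otimes\bar\Phi)$ for random channels in the violating range. Hastings conjectured that entanglement beyond conjugate pairs does not help, and this is false for general channels [GYZ26].

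## Appendix: Quoted results

For $M\ge0$ on a bipartite space, let $h_{\rm sep}(M)$ be its largest expectation in a unit product vector. In tensor products of such operators, the factors are grouped by party.

**Theorem A.1** ([GYZ26, Theorem 1]). *For positive semidefinite $M_1,\dots,M_N$ on finite-dimensional bipartite spaces,*
$$h_{\rm sep}(M_1\otimes\dots\otimes M_N)^2\le\prod_ih_{\rm sep}(M_i\otimes\bar M_i).$$

**Theorem A.2** ([BC22, Theorem 1]). *Let $Y,Y'$ be independent tuples of Gaussian matrices as in Section 4. For every polynomial $\mathcal P$ in $Y_a\otimes I$, $I\otimes Y'_a$ and their adjoints, almost surely*
$$\|\mathcal P(Y,Y')\|\to\|\mathcal P(Y^\infty,Y^\infty)\|_{\min}\qquad(l\to\infty).$$

This is stated in [BC22] for GUE matrices; our form follows by taking real and imaginary parts. Convergence also holds in every $L^p$, since the norms $\|Y_a\|$ have bounded moments. The case of one tensor factor is the theorem of Haagerup and Thorbjørnsen, and implies convergence of spectra for Hermitian polynomials.

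Finally, we use standard Gaussian inequalities [BGL14]. A Gaussian measure $\gamma'$ with covariance at most $vI$ satisfies
$$\operatorname{Var}_{\gamma'}q\le v\int|\nabla q|^2d\gamma',\qquad D(P\|\gamma')\le\frac v2\int\Big|\nabla\log\frac{dP}{d\gamma'}\Big|^2dP .$$
Along the Ornstein–Uhlenbeck flow $X_s=e^{-s}X+\sqrt{1-e^{-2s}}\,Z$, the relative Fisher information $\mathcal I(X_s)=-\frac d{ds}D(X_s)$ is nonincreasing, and
$$D(X_s)\le e^{-2s}D(X),\qquad \mathcal I(X_s)\le D(X)/s.\tag{A.1}$$
In Theorem 3.5 we take $s=\log2$.
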